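\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assume}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Dict}{\mathscr{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}

\title{Nonnegative Matrix Factorization Has an Efficient\\ Approximation Scheme at Every Fixed Rank}
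\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nonnegative matrix factorization (NMF) of fixed rank $r$ is solvable in polynomial time when an exact factorization exists. Otherwise, minimizing the Frobenius error is strongly NP-hard already for $r=2$, and the known approximation guarantee scales with the norm of the data. We determine how closely the optimal error itself can be approached. For an arbitrary $n\times n$ matrix, we give a deterministic algorithm that comes within a factor $1+\epsilon$ of the optimum in time $2^{O(r^{2}/\epsilon)}(2^{r}n)^{O(r^{2})}$, up to a polynomial in the input length. The same bound holds for symmetric NMF. For every fixed $r\ge2$, the dependence on $\epsilon$ is optimal: time $2^{o(1/\epsilon)}\poly(n)$ would refute the Gap Exponential Time Hypothesis. Like Zhang's construction of spurious local minima, the algorithm designs the kernel of a least-squares problem without regard to the operator behind it.
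\end{abstract}

\section{Introduction}

Nonnegative matrix factorization (NMF) is a standard way to extract interpretable features from images, documents and spectra~\cite{lee,gillis}. Given a matrix $M\in\R^{n_{1}\times n_{2}}$ and a rank $r$, it asks us to solve\footnote{We write $\|\cdot\|$ for the Frobenius norm, $\|\cdot\|_{\op}$ for the spectral norm, and $\|\cdot\|_{1}$ for the sum of the absolute values of the entries. The relation $\ge$ is entrywise.}
\begin{equation}
\min_{L\in\R^{n_{1}\times r},\,R\in\R^{n_{2}\times r}}\quad g(L,R)=\|M-LR^{T}\|^{2}\quad\text{subject to}\quad L\ge0,\quad R\ge0.\label{eq:nmf}
\end{equation}
In clustering~\cite{kuang}, the matrix $M\in\R^{n\times n}$ is symmetric, and one solves instead
\begin{equation}
\min_{U\in\R^{n\times r}}\quad f(U)=\|M-UU^{T}\|^{2}\quad\text{subject to}\quad U\ge0.\label{eq:sym}
\end{equation}
We write $\OPT$ for the optimal value of either problem, and set $n=\max\{n_{1},n_{2}\}$. In applications, $r$ is small and the data are noisy, so that $\OPT>0$.

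Two recent results limit what can be expected in this regime. Zhang~\cite{zhang} showed that both problems can have spurious local minima for every $r\ge2$, on instances with $\OPT=0$. Local optimality therefore gives no approximation ratio. Vandaele~\cite{vandaele} showed that both are strongly NP-hard for $r=2$, so global optimality is out of reach too. Between the two lies the multiplicative form of a question of Arora, Ge, Kannan and Moitra~\cite[Question~1.1]{agkm}: \emph{When the rank is fixed, can a nonnegative factorization with nearly optimal error be computed in polynomial time?}

This paper answers the question affirmatively and determines the price of accuracy.
\begin{itemize}
\item If $M$ itself has bounded rank, then both problems can be solved to any number of bits in polynomial time (Proposition~\ref{prop:low}).
\item For \emph{arbitrary} $M$, both problems can be solved to within a factor $1+\epsilon$ in time $2^{O(1/\epsilon)}\poly(n)$ for every fixed $r$ (Theorem~\ref{thm:main}). The exponent of $n$ is $O(r^{2})$, as it is for exact factorization, and does not depend on $\epsilon$.
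\item For every fixed $r\ge2$, the factor $2^{O(1/\epsilon)}$ is \emph{optimal} under the Gap Exponential Time Hypothesis (Theorem~\ref{thm:hard}). The remaining case $r=1$ is solved, for $M\ge0$, by the leading singular vectors.
\end{itemize}
We first explain why the existing techniques stop short of these bounds.

\subsection{Provable factorization via variable reduction}

Deciding whether $\OPT=0$ is NP-hard when $r$ is part of the input~\cite{vavasis}. Arora et al.~\cite{agkm} showed that it takes polynomial time for fixed $r$, and that time $n^{o(r)}$ would refute the Exponential Time Hypothesis (ETH). Moitra~\cite{moitra} improved the running time to $(2^{r}n)^{O(r^{2})}$, and Elbassioni and Nguyen~\cite{en} treated the symmetric case. These algorithms follow one plan. An exact factorization forces $\rank(M)\le r$, which allows the factors to be written in terms of a number of real unknowns that depends only on $r$. The unknowns are then found by real algebraic geometry.

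A noisy matrix typically has full rank, so the plan no longer applies. One remedy is to enumerate a net in a leading singular subspace. This gives errors that scale with $\|M\|$, as in the scheme of Asteris et al.~\cite{asteris} for orthogonal NMF. For (\ref{eq:nmf}) itself, Arora et al.~\cite{agkm} proved that if $\sqrt{\OPT}\le\alpha\|M\|$, then one can find nonnegative factors with
\[
\|M-LR^{T}\|\le O(r^{1/4}\alpha^{1/2})\,\|M\|
\]
in time $2^{\poly(r\log(1/\alpha))}\poly(n)$. This is still the fixed-rank guarantee recorded in~\cite{vandaele}, and it is the best that we know of for general inputs. The ratio that it certifies grows without bound as the fit improves.

A second remedy is to compress the problem and keep the compressed coordinates as real unknowns. Razenshteyn, Song and Woodruff~\cite{rsw} introduced this method for weighted low-rank approximation. It yields relative error, but the number of unknowns grows with $1/\epsilon$. The closest result to ours in this direction is due to Bhaskara et al.~\cite{bhaskara}. They obtain a factor $1+\epsilon$ for \emph{projective} NMF, a different problem in which the nonnegative factor must have orthonormal columns. Their running time has $O(r^{3}/\epsilon)$ in the exponent of $n$.

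\subsection{Optimal approximation via kernel design}

Our approach resembles the idea behind the main counterexample in~\cite{zhang}. A least-squares cost sees its operator $\A$ only through the kernel $\A^{*}\A$ and the associated linear term. One may therefore perturb these data directly, within a family that has few parameters, until the first-order conditions on the orthant hold exactly at a point of interest. Zhang does this to make a bad point locally optimal. We do it to give a good point a short description.

In (\ref{eq:nmf}), the operator $R\mapsto LR^{T}$ is unknown, but its kernel is multiplication by the $r\times r$ matrix $L^{T}L$, and its linear term is $M^{T}L$. We search over kernels and linear terms, and never require that they arise from a nonnegative $L$. The first-order conditions of (\ref{eq:sym}) are those of (\ref{eq:nmf}) at $L=R=U$, a relation also used in~\cite{zhang}, so the same search serves both problems.

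When $M$ has low rank, the linear term already has few parameters. Below, $M$ is rational and may have entries of either sign, $\ell$ is its encoding length, and time is counted in bit operations.

\begin{prop}\label{prop:low}
Let $\rank(M)\le d$. For each of (\ref{eq:nmf}) and (\ref{eq:sym}), and for any integer $b\ge1$, rational nonnegative factors of cost at most $\OPT+2^{-b}$ can be computed in time $(2^{r}n)^{O(r(r+d))}\poly(\ell,b)$. In time $(2^{r}n)^{O(r(r+d))}\poly(\ell)$, one can also decide whether $\OPT=0$, and otherwise compute a positive rational lower bound on $\OPT$.
\end{prop}

Our main result removes the assumption on $M$.

\begin{thm}\label{thm:main}
For each of (\ref{eq:nmf}) and (\ref{eq:sym}), there is a deterministic algorithm that takes $M$, $r\ge1$ and $0<\epsilon\le1$, runs in time
\[
2^{O(r^{2}/\epsilon)}\,(2^{r}n)^{O(r^{2})}\poly(\ell),
\]
and either reports correctly that $\OPT=0$, or returns rational nonnegative factors with $r$ columns whose cost is at most $(1+\epsilon)\OPT$.
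\end{thm}

\begin{rem}
The first alternative is needed because exact factors can be forced to be irrational~\cite{chistikov}. In that case $\rank(M)\le r$, and Proposition~\ref{prop:low} supplies factors to any accuracy.
\end{rem}

Thus, noise multiplies Moitra's bound for exact factorization by a factor that is independent of $n$. The proof splits the linear term in two. Its component along the top $r$ singular vectors can be arbitrarily large relative to the optimal error, and we keep it as $r^{2}$ real unknowns. The rest, measured in the norm defined by the kernel, is controlled by the optimal error, and we round it to a coarse grid. The symmetric case is harder, because negative eigenvalues of $M$ amplify the rounding error and must be compensated.

The exponential dependence on $1/\epsilon$ is unavoidable. The hypothesis Gap-ETH is recalled in Section~\ref{sec:hard}.

\begin{thm}\label{thm:hard}
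Fix $r\ge2$. Under Gap-ETH, no algorithm approximates (\ref{eq:nmf}) or (\ref{eq:sym}) within a factor $1+\epsilon$ in time $2^{o(1/\epsilon)}\poly(\ell)$. Under ETH, none does so in time $2^{O(1/\epsilon^{c})}\poly(\ell)$ for any $c<1$. Both claims hold for symmetric nonnegative integer matrices $M$ with polynomially bounded entries and $\OPT>0$, even if the algorithm may return any nonnegative matrix of rank at most $r$.
\end{thm}

The construction combines two further features of the examples in~\cite{zhang}: a heavy block next to a light one, and a copositivity test that appears at the boundary of the orthant. We attach the heavy block by the bordering and Schur complement argument of~\cite{vandaele}, which also reports a concurrent proof of rank-2 hardness posted by Colbrook. The reduction in~\cite{vandaele} turns a graph on $t$ vertices into a relative gap of order $t^{-5}$. The new ingredient here is a light block for which a formula of size $t$ gives a gap of order $1/t$, as needed to match Theorem~\ref{thm:main}.

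\subsection{Organization}

Section~\ref{sec:prelim} defines the families of kernels and shows how to optimize over one of them. Section~\ref{sec:scheme} proves Theorem~\ref{thm:main} by exhibiting a short list of families, one of which contains a nearly optimal point. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Section~\ref{sec:low} proves Proposition~\ref{prop:low}, using only Section~\ref{sec:prelim}. Section~\ref{sec:conclu} lists the questions that remain.

\section{Preliminaries}\label{sec:prelim}

\subsection{Kernels and first-order conditions}

Both problems attain their minimum. Indeed, $f$ is coercive. For $g$, each rank-one term lies entrywise between $0$ and $LR^{T}$, so we may rescale the columns and restrict to a compact set.

Given a symmetric $r\times r$ matrix $K\succ0$ and a matrix $C$ with $r$ columns, define
\[
\Phi(K,C)=\argmin_{V\ge0}\;\phi_{K,C}(V),\qquad\phi_{K,C}(V)=\inner{VK}V-2\inner CV.
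\]
The cost is strictly convex, so $V=\Phi(K,C)$ if and only if
\begin{equation}
V\ge0,\qquad VK-C\ge0,\qquad\inner{VK-C}V=0.\label{eq:foc}
\end{equation}
Expanding the quadratic at this $V$ and using (\ref{eq:foc}) gives
\begin{equation}
\phi_{K,C}(V')\ge\phi_{K,C}(V)+\|(V'-V)K^{1/2}\|^{2}\quad\text{for all }V'\ge0.\label{eq:growth}
\end{equation}
A \emph{dictionary} is a matrix $B$ with a small number $d$ of columns. It generates the family of nonnegative factors
\[
\F(B)=\{\Phi(K,BY):K\succ0,\ Y\in\R^{d\times r}\},
\]
in which the kernel is free and the linear term is confined to the range of $B$.

\subsection{Optimizing over kernels}

We use two standard algorithms~\cite[Theorems 13.22 and 14.16]{bpr}. Consider $s$ polynomials in $\nu$ variables, of degree at most $D\ge2$, with integer coefficients of at most $\beta$ bits. In time $(sD)^{O(\nu)}\poly(\beta)$ one can:
\begin{enumerate}
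\item[(i)] list the sign vectors that they realize on $\R^{\nu}$, each with an algebraic point that realizes it;
\item[(ii)] project the set defined by a sign vector onto one coordinate, and describe the projection by sign conditions on univariate integer polynomials.
\end{enumerate}
The next lemma applies these after Cramer's rule, in the manner of~\cite{agkm,moitra}.

\begin{lem}\label{lem:search}
Let $v$ be the infimum of $f$ over $\F(B)$, or of $g$ over $\F(B_{1})\times\F(B_{2})$, where the dictionaries are rational and have at most $d$ columns. Let $\ell$ bound the encoding length of all the data, and write $\T=(2^{r}n)^{O(r(r+d))}$.
\begin{enumerate}
\item[(a)] In time $\T\poly(\ell)$ one can decide whether $v=0$, and otherwise compute a positive rational lower bound on $v$.
\item[(b)] In time $\T\poly(\ell,b)$ one can compute rational nonnegative factors of cost at most $v+2^{-b}$.
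\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ collect the entries of $(K,Y)$ for each factor, so that there are $\nu\le2r(r+d)$ unknowns. The condition $K\succ0$ says that $r$ leading minors are positive.

Conditions (\ref{eq:foc}) decouple over the rows. Let $c$ be a row of $BY$ and $x$ the corresponding row of $\Phi(K,BY)$, both written as columns. For $J\subseteq\{1,\dots,r\}$, let $x^{J}$ equal $K_{JJ}^{-1}c_{J}$ on $J$ and zero elsewhere. If
\begin{equation}
(x^{J})_{j}\ge0\ \text{ for }j\in J,\qquad(Kx^{J}-c)_{j}\ge0\ \text{ for }j\notin J,\label{eq:test}
\end{equation}
then $x=x^{J}$ by (\ref{eq:foc}). At least one $J$ passes this test, namely the support of $x$. After multiplication by $\det K_{JJ}>0$, the test consists of $r$ polynomial inequalities in $z$ of degree at most $r$. Hence the signs of $O(nr2^{r})$ polynomials determine whether $K\succ0$, and determine a valid $J$ for every row. We list the realizable sign vectors with positive definite kernels by (i), and call the corresponding sets of $z$ cells.

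On a cell, the entries of a factor are rational functions of $z$ with the common denominator $\prod_{J}\det K_{JJ}>0$. Numerators and denominator have degree at most $r2^{r}$. The cost is therefore a ratio $\pi_{1}(z)/\pi_{2}(z)$ of polynomials of degree at most $4r2^{r}$, with $\pi_{2}>0$. These have at most $(4r2^{r}+1)^{\nu}$ monomials, and can be expanded in time $\T\poly(\ell)$.

Adjoin a variable $t$ and the inequality $\pi_{1}(z)<t\pi_{2}(z)$, and project onto $t$ by (ii). The result is the interval $(v',\infty)$, where $v'$ is the infimum of the cost on the cell. Its endpoint must be a root of one of the nonzero polynomials that describe it. Cauchy's root bound, applied to every cell, yields an integer $\beta\le\T\poly(\ell)$ such that $v=0$ or $v\ge2^{-\beta}$. For any rational $t$, we can test whether $v<t$ by applying (i) to each cell. The choice $t=2^{-\beta}$ proves (a).

For (b), note that $0\le v\le\|M\|^{2}$, since $Y=0$ gives the zero factor. Bisection on $t$ produces an algebraic point $z$ of cost below $v+2^{-b-1}$. The entries of the associated factors are algebraic numbers whose degrees and bit sizes are at most $\T\poly(\ell,b)$. In particular, their magnitudes are at most $2^{\T\poly(\ell,b)}$. The cost is a quartic polynomial in these entries, so replacing them by nonnegative rationals accurate to $\T\poly(\ell,b)$ bits changes it by at most $2^{-b-1}$.
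\end{proof}

\section{Approximation scheme for any $M$ and any $r\ge1$}\label{sec:scheme}

Fix a singular value decomposition of $M$, with singular values $\sigma_{1}\ge\sigma_{2}\ge\cdots$ and right singular vectors $p_{1},p_{2},\dots$, and extend both sequences by zeros. For problem (\ref{eq:sym}), we take the $p_{i}$ to be eigenvectors. For an integer $k\ge r$, set
\[
P=[p_{1},\dots,p_{r+k}],\qquad\tau^{2}=\sum_{i>r}\sigma_{i}^{2}.
\]
The Eckart--Young theorem and the ordering of the singular values give
\begin{equation}
\tau^{2}\le\OPT,\qquad\sigma_{r+k+1}^{2}\le\tau^{2}/k.\label{eq:tail}
\end{equation}
The algorithm will try every dictionary in the list
\[
\Dict_{k}(M)=\{PZ:Z\in\Z^{(r+k)\times3r},\ \|Z\|_{1}\le6rk\}.
\]
There are at most $2^{a}\binom{a+a'}{a}\le2^{2a+a'}$ vectors in $\Z^{a}$ with $\ell_{1}$ norm at most $a'$. Since $3r(r+k)\le6rk$, the list has at most $2^{18rk}$ members, whatever the size of $M$.

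We first show that every linear term is close to the range of such a dictionary. The error is measured relative to the kernel, which makes the bound independent of the scale and conditioning of the factor.

\begin{lem}\label{lem:net}
Let $L\in\R^{n_{1}\times r}$, $\mu>0$ and $K=L^{T}L+\mu I$. There exist $Z\in\Z^{(r+k)\times2r}$ and real matrices $Y,F$ such that
\[
M^{T}L=PZY+FK^{1/2},\qquad\|Z\|_{1}\le2rk,\qquad\|F\|^{2}\le2r\tau^{2}/k.
\]
\end{lem}

\begin{proof}
Take the first $r$ columns of $Z$ to be the unit vectors $\e_{1},\dots,\e_{r}$. If $\tau=0$, these suffice with $F=0$, so assume $\tau>0$. The matrix $Q=LK^{-1/2}$ satisfies $Q^{T}Q\preceq I$. For each column $q$ of $Q$, we can therefore write
\[
M^{T}q=\sum_{i}\sigma_{i}\theta_{i}p_{i},\qquad\sum_{i}\theta_{i}^{2}\le1,\qquad\sum_{i>r}|\sigma_{i}\theta_{i}|\le\tau,
\]
where the last bound is Cauchy--Schwarz. For $r<i\le r+k$, round $\sigma_{i}\theta_{i}$ toward zero to a multiple $(\tau/k)z_{i}$ with $z_{i}\in\Z$, and put $z_{i}=0$ for $i\le r$. Then $\|z\|_{1}\le k$. Each rounding error is at most $\min\{\tau/k,|\sigma_{i}\theta_{i}|\}$ in magnitude, so their squares sum to at most $\tau^{2}/k$. By (\ref{eq:tail}), the terms with $i>r+k$ have total squared norm at most $\tau^{2}/k$. Thus $M^{T}q$ has squared distance at most $2\tau^{2}/k$ from the span of $p_{1},\dots,p_{r},Pz$.

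Use the $r$ vectors $z$ as the remaining columns of $Z$. Then $\|Z\|_{1}\le r+rk$, and $M^{T}Q=PZY_{0}+F$ for some $Y_{0}$ and some $F$ with $\|F\|^{2}\le2r\tau^{2}/k$. Multiply on the right by $K^{1/2}$.
\end{proof}

\subsection{Asymmetric factorization}

For (\ref{eq:nmf}), we replace one factor at a time. The point of the next proof is that an error $F$ in the linear term costs only $\|F\|^{2}$, even if it changes which constraints are active.

\begin{lem}\label{lem:asym}
There exist $B_{1}\in\Dict_{k}(M^{T})$ and $B_{2}\in\Dict_{k}(M)$ such that the infimum of $g$ over $\F(B_{1})\times\F(B_{2})$ is at most $\OPT+4r\tau^{2}/k\le(1+4r/k)\OPT$.
\end{lem}

\begin{proof}
Take any $L,R\ge0$ and $\mu>0$. Let $K,Z,Y,F$ be as in Lemma~\ref{lem:net}, and put $C=PZY$ and $\tilde{R}=\Phi(K,C)$. Padding $Z$ with zero columns shows that $\tilde{R}\in\F(B_{2})$ for some $B_{2}\in\Dict_{k}(M)$. For every $V$,
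\[
g(L,V)+\mu\|V\|^{2}=\|M\|^{2}+\phi_{K,C}(V)-2\inner F{VK^{1/2}}.
\]
Write $E=(\tilde{R}-R)K^{1/2}$. By (\ref{eq:growth}) we have $\phi_{K,C}(\tilde{R})\le\phi_{K,C}(R)-\|E\|^{2}$, and so
\begin{align*}
g(L,\tilde{R}) & \le g(L,R)+\mu\|R\|^{2}-\|E\|^{2}-2\inner FE\\
 & \le g(L,R)+\mu\|R\|^{2}+\|F\|^{2}\\
 & \le g(L,R)+\mu\|R\|^{2}+2r\tau^{2}/k.
\end{align*}
Apply this step to an optimal pair $(L,R)$, and then apply it to $M^{T}$ and the pair $(\tilde{R},L)$. We obtain $\tilde{L}\in\F(B_{1})$ for some $B_{1}\in\Dict_{k}(M^{T})$, with
\[
g(\tilde{L},\tilde{R})\le\OPT+4r\tau^{2}/k+\mu(\|L\|^{2}+\|R\|^{2}).
\]
The lists are finite, so some pair $(B_{1},B_{2})$ occurs for arbitrarily small $\mu$.
\end{proof}

\subsection{Symmetric factorization}

For (\ref{eq:sym}), both copies of the factor move at once. A displacement $\Delta$ then adds a multiple of $-\inner{M\Delta}{\Delta}$ to the cost, which can be large if $M$ has large negative eigenvalues. We will suppress $\Delta$ along their eigenvectors by adding a Lagrange multiplier to the linear term.

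The multiplier must also lie on a coarse grid. We round it one coordinate at a time and reoptimize after each step, in the spirit of Babai's nearest plane method~\cite{babai}. The resulting bound involves the sum of the squared curvatures, which in our application is controlled by $\OPT$.

\begin{lem}\label{lem:round}
Let $\varphi:\R^{m}\to\R$ be continuous and coercive. Suppose that a map $\xi:\R^{m}\to\R^{m}$ and numbers $a_{i}>0$ satisfy
\begin{equation}
\varphi(x+y)\le\varphi(x)+\inner{\xi(x)}y+\frac{1}{2}\sum_{i}a_{i}y_{i}^{2}\quad\text{for all }x,y.\label{eq:smooth}
\end{equation}
Then, for any step sizes $0<h_{i}\le h$, there is a point $x$ with $x_{i}\in h_{i}\Z$ for all $i$ and $\|\xi(x)\|^{2}\le\frac{h^{2}}{4}\sum_{i}a_{i}^{2}$.
\end{lem}

\begin{proof}
Order the coordinates so that $a_{1}\ge\dots\ge a_{m}$, and put $a_{m+1}=0$. We choose $x_{m},\dots,x_{1}$ in turn. Given $x_{j+1},\dots,x_{m}$, let $\varphi_{j}$ be the minimum of $\varphi$ over the first $j$ coordinates, attained at $z$. Then $\xi_{j}(z)=0$, since otherwise (\ref{eq:smooth}) would give a smaller value. Let $x_{j}$ be a multiple of $h_{j}$ nearest to $z_{j}$. By (\ref{eq:smooth}), $\varphi_{j-1}\le\varphi_{j}+a_{j}h^{2}/8$, where $\varphi_{0}=\varphi(x)$.

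Now apply (\ref{eq:smooth}) at the final point $x$, with $y_{i}=-\xi_{i}(x)/a_{i}$ for $i\le j$ and $y_{i}=0$ for $i>j$. Since $\varphi(x+y)\ge\varphi_{j}$, this gives
\[
\sum_{i\le j}\frac{\xi_{i}(x)^{2}}{a_{i}}\le2(\varphi_{0}-\varphi_{j})\le\frac{h^{2}}{4}\sum_{i\le j}a_{i}.
\]
Multiply by $a_{j}-a_{j+1}\ge0$ and sum over $j$.
\end{proof}

We now construct a nearly optimal factor as the minimizer of a convex quartic, chosen so that its first-order conditions take the form (\ref{eq:foc}). A quartic of this kind is used as a reference function for gradient methods in~\cite{dragomir}. The construction depends on an optimal solution, but the algorithm needs only the existence of the result.

\begin{lem}\label{lem:sym}
Suppose that $\OPT>0$ in (\ref{eq:sym}). There exist $B\in\Dict_{k}(M)$ and $V\in\F(B)$ such that $f(V)\le(1+52r/k)\OPT$.
\end{lem}

\begin{proof}
Let $U$ be optimal, and put
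\[
\mu=\sqrt{\OPT/k},\qquad G=U^{T}U,\qquad K=G+\mu I.
\]
By Lemma~\ref{lem:net} and (\ref{eq:tail}), we have $MU=C+F_{0}K^{1/2}$ with $C=PZY$, $\|Z\|_{1}\le2rk$ and $\|F_{0}\|^{2}\le2r\mu^{2}$. Set $F=F_{0}+\mu UK^{-1/2}$. Since $\|UK^{-1/2}\|^{2}\le r$,
\begin{equation}
UK-C=(UG-MU)+FK^{1/2},\qquad\|F\|^{2}\le(1+\sqrt{2})^{2}r\mu^{2}\le6r\mu^{2}.\label{eq:F}
\end{equation}

Let $-\lambda_{1},\dots,-\lambda_{s}$ be the eigenvalues of $M$ that are smaller than $-\mu$, and let the columns of $W$ be their eigenvectors. These are columns of $P$, because $\sigma_{r+k+1}\le\mu$ by (\ref{eq:tail}). With $A=W\diag(\sqrt{\lambda_{1}},\dots,\sqrt{\lambda_{s}})$, we have
\begin{equation}
M+\mu I+AA^{T}\succeq0,\qquad\sum_{i}\frac{\lambda_{i}}{\mu}\le\sum_{i}\frac{\lambda_{i}^{2}}{\mu^{2}}\le k.\label{eq:neg}
\end{equation}
The last inequality holds because $UU^{T}\succeq0$ implies $\sum_{i}\lambda_{i}^{2}\le\|M-UU^{T}\|^{2}$. If $s=0$, all terms below that involve $A$ or $\Lambda$ are absent.

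\emph{Step 1: a convex surrogate.} Let $\omega(V)=\frac{1}{2}\|V^{T}V\|^{2}+\mu\|V\|^{2}$, and write $\Delta=V-U$. Using $V^{T}V-G=U^{T}\Delta+\Delta^{T}U+\Delta^{T}\Delta$, we obtain
\begin{equation}
\omega(V)-\omega(U)=\tfrac{1}{2}\|V^{T}V-G\|^{2}+\|\Delta K^{1/2}\|^{2}+2\inner{UK}{\Delta}.\label{eq:omega}
\end{equation}
The same identity holds at any base point. It shows that $\nabla\omega(V)=2V(V^{T}V+\mu I)$, and that $\omega(V)-\mu\|V\|^{2}$ is convex. Define
\[
\D(V)=\tfrac{1}{2}\|V^{T}V-G\|^{2}+\|\Delta K^{1/2}\|^{2}+2\inner{UG-MU}{\Delta}.
\]
We have $\nabla f(U)=4(UG-MU)$, so the last term is nonnegative for $V\ge0$ by the optimality of $U$. Hence
\begin{equation}
\D(V)\ge\|\Delta K^{1/2}\|^{2}\quad\text{for all }V\ge0.\label{eq:Dlow}
\end{equation}
Expanding $f(V)=\|M\|^{2}-2\inner{MV}V+\|V^{T}V\|^{2}$ in the same way, and using (\ref{eq:neg}), gives
\begin{equation}
\tfrac{1}{2}[f(V)-f(U)]=\D(V)-\inner{(M+\mu I)\Delta}{\Delta}\le\D(V)+\|A^{T}\Delta\|^{2}.\label{eq:fup}
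\end{equation}
For a multiplier $\Lambda\in\R^{s\times r}$, let $V_{\Lambda}$ be the unique minimizer over $V\ge0$ of
\begin{align}
\psi_{\Lambda}(V) & =\omega(V)-\omega(U)-2\inner{C-A\Lambda}{V-U}\nonumber \\
 & =\D(V)+2\inner F{\Delta K^{1/2}}+2\inner{\Lambda}{A^{T}\Delta}.\label{eq:psi}
\end{align}
The second line follows from (\ref{eq:F}) and (\ref{eq:omega}). We have $\psi_{\Lambda}(V_{\Lambda})\le\psi_{\Lambda}(U)=0$. Comparing the first-order conditions of $\psi_{\Lambda}$ with (\ref{eq:foc}) shows that
\begin{equation}
V_{\Lambda}=\Phi\bigl(V_{\Lambda}^{T}V_{\Lambda}+\mu I,\;C-A\Lambda\bigr).\label{eq:member}
\end{equation}

\emph{Step 2: rounding the multiplier.} Define
\[
\varphi(\Lambda)=\tfrac{1}{2}\|\Lambda\|^{2}-\tfrac{1}{2}\psi_{\Lambda}(V_{\Lambda}),\qquad\xi(\Lambda)=\Lambda-A^{T}(V_{\Lambda}-U).
\]
The function $\varphi$ is finite and convex, hence continuous. It is coercive because $\varphi(\Lambda)\ge\frac{1}{2}\|\Lambda\|^{2}$. For any $\Gamma\in\R^{s\times r}$ and $V\ge0$, strong convexity gives
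\begin{align*}
\psi_{\Lambda+\Gamma}(V) & \ge\psi_{\Lambda}(V_{\Lambda})+\mu\|V-V_{\Lambda}\|^{2}+2\inner{A\Gamma}{V-U}\\
 & \ge\psi_{\Lambda}(V_{\Lambda})+2\inner{A\Gamma}{V_{\Lambda}-U}-\|A\Gamma\|^{2}/\mu.
\end{align*}
Minimizing the left side over $V$ yields
\[
\varphi(\Lambda+\Gamma)\le\varphi(\Lambda)+\inner{\xi(\Lambda)}{\Gamma}+\frac{1}{2}\sum_{i,j}\Bigl(1+\frac{\lambda_{i}}{\mu}\Bigr)\Gamma_{ij}^{2}.
\]
As $\lambda_{i}>\mu$, condition (\ref{eq:smooth}) holds with $a_{ij}=2\lambda_{i}/\mu$. Apply Lemma~\ref{lem:round} with $h=\mu/\sqrt{k}$ and $h_{ij}=h\sqrt{\mu/\lambda_{i}}$. We obtain a multiplier $\Lambda$ and a matrix $Z'\in\Z^{s\times r}$ such that
\begin{equation}
\Lambda_{ij}=h\sqrt{\mu/\lambda_{i}}\,Z'_{ij},\qquad\|\xi(\Lambda)\|^{2}\le h^{2}r\sum_{i}\frac{\lambda_{i}^{2}}{\mu^{2}}\le r\mu^{2}.\label{eq:grid}
\end{equation}

\emph{Step 3: the cost and the dictionary.} Take $V=V_{\Lambda}$ for this multiplier. Then
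\begin{align*}
2\inner{\Lambda}{A^{T}\Delta} & =\|\Lambda\|^{2}+\|A^{T}\Delta\|^{2}-\|\xi(\Lambda)\|^{2},\\
2\inner F{\Delta K^{1/2}} & \ge-2\|F\|^{2}-\tfrac{1}{2}\D(V),
\end{align*}
where the second line uses (\ref{eq:Dlow}). Substituting both into (\ref{eq:psi}) and recalling that $\psi_{\Lambda}(V)\le0$, we find
\[
\tfrac{1}{2}\D(V)+\|A^{T}\Delta\|^{2}+\|\Lambda\|^{2}\le2\|F\|^{2}+\|\xi(\Lambda)\|^{2}\le13r\mu^{2}.
\]
By (\ref{eq:fup}), it follows that $f(V)-f(U)\le52r\mu^{2}=(52r/k)\OPT$. It also follows that $\|\Lambda\|/h\le\sqrt{13rk}$. Therefore (\ref{eq:grid}), Cauchy--Schwarz and (\ref{eq:neg}) give
\[
\|Z'\|_{1}\le\frac{\|\Lambda\|}{h}\Bigl(r\sum_{i}\frac{\lambda_{i}}{\mu}\Bigr)^{1/2}\le\sqrt{13}\,rk\le4rk.
\]
The columns of $W$ are distinct columns of $P$, so $B=[PZ,\,WZ']$ belongs to $\Dict_{k}(M)$. Finally, the columns of $C-A\Lambda=PZY-h\sqrt{\mu}\,WZ'$ lie in the range of $B$, and hence $V\in\F(B)$ by (\ref{eq:member}).
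\end{proof}

\subsection{The algorithm}

To summarize, the algorithm runs Lemma~\ref{lem:search} on every dictionary, or pair of dictionaries, in the lists and keeps the best result. It remains to deal with the fact that singular vectors need not be rational.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $1/\epsilon$ is an integer. If $\rank(M)\le r$, use Proposition~\ref{prop:low} with $d=r$. It either reports $\OPT=0$ or gives a rational $0<v_{0}\le\OPT$. In the second case, run it again with the least $b\ge1$ for which $2^{-b}\le\epsilon v_{0}$.

Suppose now that $\rank(M)>r$. The product of the nonzero squared singular values of an integer matrix is a positive integer. After clearing denominators, this yields a rational $\underline{\sigma}\ge2^{-\poly(\ell)}$ with $\underline{\sigma}\le\sigma_{r+1}\le\sqrt{\OPT}$. Put $\eta=\epsilon/12$.

We compute a matrix $M'$ with $\|M-M'\|\le\eta\underline{\sigma}$ that has an exactly rational singular value decomposition, or eigendecomposition in the case of (\ref{eq:sym}). This takes time $\poly(\ell,\log(1/\epsilon))$. Indeed, these decompositions can be approximated in time polynomial in $\ell$ and in the number of bits of accuracy~\cite{pan}. Householder triangularization expresses each orthogonal factor, to the required accuracy, as a product of a diagonal sign matrix and at most $n$ reflections $I-2ww^{T}/w^{T}w$. Rounding each $w$ to a rational vector keeps the product exactly orthogonal. We also round the diagonal factor, and let $M'$ be the product of the rounded factors.

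Let $\OPT'$ be the optimal value for $M'$. By the triangle inequality,
\[
0<(1-\eta)\sqrt{\OPT}\le\sqrt{\OPT'}\le(1+\eta)\sqrt{\OPT}.
\]
Take $k=52r/\eta$, and the least $b\ge1$ with $2^{-b}\le\eta\underline{\sigma}^{2}$. Run Lemma~\ref{lem:search}(b) for $M'$, with $d=3r$, on every member of $\Dict_{k}(M')$ in the symmetric case, and of $\Dict_{k}(M'^{T})\times\Dict_{k}(M')$ in the asymmetric case. There are at most $2^{36rk}=2^{O(r^{2}/\epsilon)}$ runs, which gives the stated time. Let $X$ be the product of the best factors found. By Lemmas~\ref{lem:asym} and~\ref{lem:sym},
\[
\|M'-X\|^{2}\le(1+\eta)\OPT'+\eta\underline{\sigma}^{2}\le(1+\eta)^{4}\OPT.
\]
Hence $\|M-X\|\le[(1+\eta)^{2}+\eta]\sqrt{\OPT}\le(1+\eta)^{3}\sqrt{\OPT}$. Since $(1+\eta)^{6}\le e^{\epsilon/2}\le1+\epsilon$, the proof is complete.
\end{proof}

\section{Matching lower bound for any $r\ge2$}\label{sec:hard}

Fix a rational $0<\gamma_{0}\le1$ and an integer $d_{0}$. A \emph{gap instance} is a CNF formula with $t$ clauses of three literals each, in which every variable occurs at most $d_{0}$ times. It is promised to be either satisfiable or \emph{far from satisfiable}, meaning that every assignment violates at least $\gamma_{0}t$ clauses.

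\begin{assume}[Gap-ETH~\cite{dinur16,mr}]\label{asm:gap}
For some $\gamma_{0}$ and $d_{0}$, no algorithm decides gap instances in time $2^{o(t)}$.
\end{assume}

The bound on occurrences is without loss of generality, by the linear-size reduction in~\cite{py}. We first turn a gap instance into a copositivity test. Such encodings are classical~\cite{ms,mk}. What matters here is that the dimension is linear in $t$, and that the gap is constant relative to the spectral norm.

\begin{lem}\label{lem:cop}
Let $m=3t$ and $\gamma=\gamma_{0}/[37(3+d_{0})]$. From a gap instance, one can construct in polynomial time a symmetric rational $m\times m$ matrix $S$ with $\|S\|_{\op}\le1$ and the following properties. If the formula is satisfiable, then $x^{T}Sx=0$ for some unit vector $x\ge0$. If it is far from satisfiable, then $x^{T}Sx\ge\gamma\|x\|^{2}$ for all $x\ge0$.
\end{lem}

\begin{proof}
Use one coordinate $x_{a}$ for each occurrence $a$ of a literal. Let $s_{j}$ be the sum of the three coordinates of clause $j$, and let $\bar{s}$ be the average of the $s_{j}$. Two occurrences \emph{conflict} if their literals are negations of each other. Define
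\[
q_{1}(x)=\sum_{j}(s_{j}-\bar{s})^{2},\qquad q_{2}(x)=\sum_{\{a,a'\}\text{ conflict}}x_{a}x_{a'},\qquad x^{T}Sx=\frac{q_{1}(x)+q_{2}(x)}{3+d_{0}}.
\]
We have $0\le q_{1}(x)\le3\|x\|^{2}$ and $|q_{2}(x)|\le d_{0}\|x\|^{2}$, so $\|S\|_{\op}\le1$. If the formula is satisfiable, pick one true literal in each clause. Both forms vanish at the indicator vector of this choice.

Now let the formula be far from satisfiable. Take $x\ge0$ with $x\ne0$, scaled so that $\bar{s}=1$. At most $4q_{1}$ clauses have $s_{j}<1/2$. In every other clause, pick an occurrence with $x_{a}\ge1/6$. There are at most $36q_{2}$ conflicting pairs among the picks. After we discard one member of each such pair, the remaining picks can all be made true. Hence $\gamma_{0}t\le36(q_{1}+q_{2})$, and
\[
\|x\|^{2}\le\sum_{j}s_{j}^{2}=t+q_{1}\le\frac{37}{\gamma_{0}}(q_{1}+q_{2}).\qedhere
\]
\end{proof}

Next, we define the light block. Its parameters are constants that do not depend on $m$:
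\[
N=\begin{bmatrix}I_{m} & I_{m}\\
I_{m} & I_{m}-\eta S
\end{bmatrix},\qquad\zeta=\frac{1}{\lceil140/\gamma\rceil},\qquad\eta=\zeta^{2},\qquad\kappa=\frac{\eta\gamma}{20}.
\]
Note that $\|N\|^{2}\le5m$ and $\|N\|_{\op}\le2+\eta$. The identity blocks force all four blocks of a good rank-one approximation to be nearly equal. A sign constraint on an off-diagonal block is therefore passed on to the block that contains $S$.

\begin{lem}\label{lem:light}
Suppose that $x^{T}Sx\ge\gamma\|x\|^{2}$ for all $x\ge0$. Let $Y\in\R^{2m\times2m}$ have rank at most one, and suppose that the entrywise negative part of its lower-left $m\times m$ block has norm at most $\zeta$. Then $\|Y-N\|^{2}>\|N\|^{2}-4+2\kappa$.
\end{lem}

\begin{proof}
Write $Y=\sigma uv^{T}$ with $\sigma\ge0$ and unit vectors $u=[u_{1};u_{2}]$, $v=[v_{1};v_{2}]$, and put $w=u^{T}Nv$. If the claim fails, then $2\sigma w-\sigma^{2}\ge4-2\kappa$. This forces $w>0$ and $w^{2}\ge4-2\kappa$, so $w\ge2-\kappa$. It also forces $\sigma\ge(2-\kappa)/(2+\eta)\ge1/2$. Since $w=(u_{1}+u_{2})^{T}(v_{1}+v_{2})-\eta u_{2}^{T}Sv_{2}$, we have
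\[
\frac{1}{2}\sum_{i,j=1}^{2}\|u_{i}-v_{j}\|^{2}+\eta\,u_{2}^{T}Sv_{2}=2-w\le\kappa.
\]
Using $|u_{2}^{T}Sv_{2}|\le1$ and $\kappa\le\eta$, we conclude that
\begin{equation}
u_{2}^{T}Sv_{2}\le\gamma/20,\qquad\|u_{i}-v_{j}\|\le2\zeta\quad\text{for all }i,j.\label{eq:close}
\end{equation}

Let $x=u_{2}$, with positive and negative parts $x=x_{+}-x_{-}$. One of $v_{1},v_{2}$ has norm at least $1/\sqrt{2}$, so $\|x\|\ge1/\sqrt{2}-2\zeta\ge2/3$. Changing the signs of both $u$ and $v$ if necessary, we may assume $\|x_{+}\|\ge\|x_{-}\|$, so that $\|x_{+}\|^{2}\ge2/9$.

The lower-left block of $Y$ is $\sigma xv_{1}^{T}$, so the negative part of $xv_{1}^{T}$ has norm at most $2\zeta$. By (\ref{eq:close}), the negative part of $xx^{T}$ has norm at most $4\zeta$. That norm equals $\sqrt{2}\|x_{+}\|\|x_{-}\|\ge\frac{2}{3}\|x_{-}\|$, and hence $\|x_{-}\|\le6\zeta$. Therefore
\[
u_{2}^{T}Sv_{2}\ge x^{T}Sx-2\zeta\ge x_{+}^{T}Sx_{+}-2\|x_{-}\|-2\zeta\ge\frac{\gamma}{5}-14\zeta\ge\frac{\gamma}{10},
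\]
which contradicts (\ref{eq:close}).
\end{proof}

Finally, we add a heavy block. It uses up $r-1$ of the available ranks and cancels the negative entries of $N$, while leaving the off-diagonal blocks of $N$ unchanged. With $c=[0_{m};\one_{m}]$ and $T=m^{2}$, define
\[
U_{0}=\begin{bmatrix}TI_{r-1}\\
c\,\e_{1}^{T}
\end{bmatrix},\qquad M=U_{0}U_{0}^{T}+\begin{bmatrix}0 & 0\\
0 & N
\end{bmatrix}=\begin{bmatrix}T^{2}I_{r-1} & T\e_{1}c^{T}\\
Tc\,\e_{1}^{T} & cc^{T}+N
\end{bmatrix}.
\]
This matrix is symmetric, and it is nonnegative because $|\eta S_{ij}|\le1$.

\begin{lem}\label{lem:heavy}
Let $m$ be sufficiently large. If the formula is satisfiable, then $f(U)=\|N\|^{2}-4$ for some $U\ge0$ with $r$ columns. If it is far from satisfiable, then $\|M-X\|^{2}>\|N\|^{2}-4+\kappa$ for every $X\ge0$ with $\rank(X)\le r$.
\end{lem}

\begin{proof}
In the first case, take $x$ from Lemma~\ref{lem:cop} and put $y=[x;x]$. Then $\|y\|^{2}=2$ and $y^{T}Ny=4$. Appending the column $[0;y]$ to $U_{0}$ gives $f(U)=\|N-yy^{T}\|^{2}=\|N\|^{2}-4$.

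In the second case, suppose that $\|M-X\|^{2}\le\|N\|^{2}-4+\kappa\le5m$. Partition $X$ in the same way as $M$. With errors measured in the Frobenius norm,
\[
X_{11}/T^{2}=I+O(m^{-7/2}),\qquad X_{12}/T=\e_{1}c^{T}+O(m^{-3/2}),\qquad X_{21}/T=c\,\e_{1}^{T}+O(m^{-3/2}).
\]
Thus $X_{11}$ is invertible. Since $\|c\|=\sqrt{m}$, the matrix $\Xi=X_{21}X_{11}^{-1}X_{12}-cc^{T}$ has norm $O(1/m)$. The Schur complement
\[
Y=X_{22}-X_{21}X_{11}^{-1}X_{12}=X_{22}-cc^{T}-\Xi
\]
has rank at most one. The lower-left block of $cc^{T}$ is zero and $X_{22}\ge0$, so the negative part of the lower-left block of $Y$ has norm at most $\|\Xi\|\le\zeta$. On the other hand, $\|Y-N\|\le\|M-X\|+\|\Xi\|$, which gives
\[
\|Y-N\|^{2}\le\|N\|^{2}-4+\kappa+O(m^{-1/2}).
\]
For large $m$, this contradicts Lemma~\ref{lem:light}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For large $m$ we have $\rank(M)\ge m>r$, so $\OPT>0$. The entries of $M$ are at most $m^{4}$ and have a common denominator of size $O(m)$. Multiplying by the square of this denominator gives an equivalent instance with polynomially bounded integer entries.

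Take $\epsilon=1/\lceil5m/\kappa\rceil$, so that $1/\epsilon=\Theta(t)$. If the formula is satisfiable, a $(1+\epsilon)$-approximation for either problem has cost at most $(1+\epsilon)(\|N\|^{2}-4)\le\|N\|^{2}-4+\kappa$. If it is far from satisfiable, Lemma~\ref{lem:heavy} shows that no nonnegative matrix of rank at most $r$ has such a cost. An algorithm that runs in time $2^{o(1/\epsilon)}\poly(\ell)$ would therefore decide gap instances in time $2^{o(t)}$, contrary to Assumption~\ref{asm:gap}.

Under ETH, 3-SAT with $t_{0}$ clauses cannot be decided in time $2^{o(t_{0})}$~\cite{ipz}. The quasi-linear PCP theorem~\cite{dinur07}, followed by~\cite{py}, reduces such a formula in polynomial time to a gap instance with $t=t_{0}(\log t_{0})^{O(1)}$ clauses. For every exponent below one, that power of $t$ is $o(t_{0})$. This proves the second claim.
\end{proof}

\section{Global optimization for inputs of bounded rank}\label{sec:low}

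To prove Proposition~\ref{prop:low}, we show that one dictionary for each factor suffices when $\rank(M)\le d$. The kernel of an optimal factor can be singular, so we approach the optimum through regularized problems.

\begin{lem}\label{lem:exact}
Let the columns of $B_{1}$ span the range of $M$, and let those of $B_{2}$ span the range of $M^{T}$. Then the infimum of $g$ over $\F(B_{1})\times\F(B_{2})$ is the optimal value of (\ref{eq:nmf}). If $M$ is symmetric, then the infimum of $f$ over $\F(B_{1})$ is the optimal value of (\ref{eq:sym}).
\end{lem}

\begin{proof}
For $\mu>0$, let $(L,R)$ minimize the coercive function $g(L,R)+\mu(\|L\|^{2}+\|R\|^{2})$ over $L,R\ge0$. By (\ref{eq:foc}), its first-order conditions say that
\[
L=\Phi(R^{T}R+\mu I,\,MR)\in\F(B_{1}),\qquad R=\Phi(L^{T}L+\mu I,\,M^{T}L)\in\F(B_{2}).
\]
Comparison with a fixed optimal pair $(L_{\star},R_{\star})$ gives $g(L,R)\le\OPT+\mu(\|L_{\star}\|^{2}+\|R_{\star}\|^{2})$.

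Likewise, a minimizer of $f(V)+2\mu\|V\|^{2}$ over $V\ge0$ satisfies $V=\Phi(V^{T}V+\mu I,\,MV)\in\F(B_{1})$, and $f(V)\le\OPT+2\mu\|U_{\star}\|^{2}$ for a fixed optimal $U_{\star}$. Let $\mu\to0^{+}$ in both cases. The reverse inequalities hold because all members of the families are nonnegative.
\end{proof}

Choose $B_{1}$ and $B_{2}$ to consist of at most $d$ columns of $M$ and of $M^{T}$, found by Gaussian elimination. Proposition~\ref{prop:low} then follows from Lemmas~\ref{lem:search} and~\ref{lem:exact}.

\section{Conclusions and future work}\label{sec:conclu}

At every fixed rank $r\ge2$, approximating NMF or symmetric NMF within a factor $1+\epsilon$ takes time $2^{\Theta(1/\epsilon)}$ up to polynomial factors. The upper bound is unconditional and makes no assumption on the data, while the lower bound assumes Gap-ETH. The freedom to choose the kernel, which produces spurious local minima in~\cite{zhang}, also gives some nearly optimal factorization a description by $O(r^{2})$ real numbers and $O(r^{2}/\epsilon)$ bits.

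Several questions remain open.

\paragraph{Joint dependence on rank and accuracy.}
Theorem~\ref{thm:hard} treats $r$ as a constant, and its instances place all of the difficulty in a single column. We do not know whether the exponent $r^{2}/\epsilon$ in Theorem~\ref{thm:main} can be reduced to about $r/\epsilon$.

\paragraph{Practical algorithms.}
Our algorithm relies on quantifier elimination and has large constants, so it is not practical as stated. For $r=2$, the supports in (\ref{eq:test}) are determined by a partition of the plane into four sectors. This may allow a direct geometric search in nearly linear time.

\paragraph{Other losses and partial observations.}
The Frobenius loss gives every row of a factor the same $r\times r$ kernel. This fails for the Kullback--Leibler loss, and for the general measurement operators considered in~\cite{zhang}. It would be useful to know which of these models still admit relative-error approximation at fixed rank.

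\end{document}
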